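\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{lemma}[theorem]{\textbf{Lemma}}
\newtheorem{prop}[theorem]{\textbf{Proposition}}
\newtheorem{cor}[theorem]{\textbf{Corollary}}
\newtheorem{claim}[theorem]{\textit{Claim}}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\pd}{\partial}
\newcommand{\cd}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
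\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\inte}{int}

\title[Two-convex hypersurfaces of arbitrary genus]{The moduli space of two-convex hypersurfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $g$, the inclusion of the space of mean convex surfaces of genus $g$ in $\R^3$ into the space of all surfaces which bound a handlebody of genus $g$ is a weak homotopy equivalence. In particular, isotopic mean convex surfaces are isotopic through mean convex surfaces. In higher dimensions, we prove that the space of two-convex hypersurfaces of genus $g\geq 2$ in $\R^{n+1}$ admits an $(n-2)$-connected map to the classifying space of the outer automorphism group of the free group of rank $g$. In genus one, the space is equivalent to the space of knots. The proof replaces mean curvature flow with surgery by a surgery procedure which can be carried out in families.
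\end{abstract}

\maketitle

\section{Introduction}

A closed, connected, embedded hypersurface $M^n\subset\R^{n+1}$, $n\geq 2$, is called \emph{two-convex} if its principal curvatures $\kappa_1\leq\dots\leq\kappa_n$ with respect to the outward normal satisfy
\begin{equation}\label{eq:2C}\tag{2C}
\kappa_1+\kappa_2>0\,.
\end{equation}
For surfaces, this is just mean convexity. The region bounded by such a hypersurface is a \emph{handlebody}, that is, a ball with some number $g$ of one-handles attached \cite{Sha,Wu}. We call $g$ the \emph{genus}, and denote by $\cX^n_g$ the space of all (unparametrized) two-convex hypersurfaces of genus $g$, with the smooth topology.

Condition \eqref{eq:2C} is the one under which mean curvature flow can be continued through its singularities by surgery. This was discovered by Huisken and Sinestrari \cite{HuSi09} for $n\geq 3$, and extended to surfaces by Brendle and Huisken \cite{BrHu} and Haslhofer and Kleiner \cite{HaKl}. The singularities are very rigid. The self-shrinking models are round spheres and necks $S^{n-1}\times\R$. The translating models are rotationally symmetric, as was shown by Haslhofer \cite{Has} for embedded flows and by Bourni and Langford \cite{BoLa} for immersed flows of dimension $n\geq 3$. So the flow cuts a two-convex hypersurface into standard pieces along standard necks. One would like to know whether such a decomposition governs the whole space $\cX^n_g$, and not only its individual members.

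The published results concern path components. Using flow with surgery, Buzano, Haslhofer and Hershkovits proved that $\cX^n_0$ is connected and conjectured that it is contractible \cite{BHH1}. They also proved that $\cX^n_1$ is connected for $n\geq 3$, that the components of $\cX^2_1$ correspond to knot types, and that every two-convex hypersurface can be deformed to a union of round spheres joined by thin tubes \cite{BHH2}. Mramor obtained a finiteness theorem by related methods \cite{Mr}. Buzano and Maillot raised the problem of finding the homotopy type of the space of mean convex embeddings of a given surface in a three-manifold, and studied its components for spheres and Heegaard tori when the Ricci curvature is non-negative \cite{BuMa}. These are extrinsic counterparts of Marques' connectedness theorem for metrics of positive scalar curvature on three-manifolds \cite{Ma}, which Bamler and Kleiner later strengthened to contractibility \cite{BaKl}.

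Our main result solves the problem in $\R^3$, for every genus. Denote by $\cH_g$ the space of all smooth surfaces in $\R^3$ which bound a compact handlebody of genus $g$. No curvature condition is imposed on these surfaces.

\begin{theorem}\label{thm:R3}
For every $g$, the inclusion $\cX^2_g\hookrightarrow\cH_g$ is a weak homotopy equivalence.
\end{theorem}

That every handlebody is isotopic to a mean convex one goes back to Lawson and Michelsohn \cite{LaMi}. Theorem \ref{thm:R3} says that this mean convex position is unique up to a contractible choice. For $g\geq 2$, even the following consequence appears to be new.

\begin{cor}\label{cor:R3}
Two closed, connected, mean convex surfaces embedded in $\R^3$ are isotopic through mean convex surfaces if and only if they are smoothly isotopic.
\end{cor}

In higher dimensions, the right comparison is with graphs. The fundamental group of a handlebody of genus $g$ is the free group $\FF_g$. Its monodromy along loops in $\cX^n_g$ is classified by a map $\cX^n_g\to B\Out(\FF_g)$.

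\begin{theorem}\label{thm:Out}
For $n\geq 3$ and $g\geq 2$, the map $\cX^n_g\to B\Out(\FF_g)$ is $(n-2)$-connected. In particular, $\cX^n_g$ is connected and, if $n\geq 4$,
\[
\pi_1(\cX^n_g)\cong\Out(\FF_g)\quad\text{and}\quad \pi_k(\cX^n_g)=0\quad\text{for}\quad 2\leq k\leq n-3\,.
\]
\end{theorem}

Together with a theorem of Galatius \cite{Ga}, this determines the stable homology of these moduli spaces.

\begin{cor}\label{cor:Out}
If $k\leq n-3$ and $g\geq 2k+4$, then $H_k(\cX^n_g;\Z)\cong H_k(\Omega_0^\infty S^\infty;\Z)$. In particular, this group is finite when $k>0$.
\end{cor}

In genus one, we find the homotopy type in every dimension. On path components, this is the main theorem of \cite{BHH2}.

\begin{theorem}\label{thm:tori}
For every $n\geq 2$, the space $\cX^n_1$ is weakly homotopy equivalent to the space $\Emb(S^1,\R^{n+1})/\Diff(S^1)$ of knots.
\end{theorem}

Our proofs retain the necks and surgeries of the Huisken--Sinestrari theory, but do not use the flow. Theorems \ref{thm:R3} and \ref{thm:Out} are proved by induction on the genus. The induction starts in Section \ref{sec:low} with unions of balls and solid tori (the case of a single ball is the statement conjectured in \cite{BHH1}). The tool used there is the theorem of Alexander, Berg and Bishop \cite{ABB93}, by which a two-convex domain is locally $\mathrm{CAT}(0)$.

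The main step is in Section \ref{sec:necks}, where we deform an arbitrary family until every member has a topologically essential round neck. We push each hypersurface inwards along the level sets of a function, and use convexity of distance functions to retract each simply connected piece before it pinches off. In Section \ref{sec:surgery}, we show that replacing necks by arcs does not change the homotopy type of the moduli space. The use of thin strings to remember a surgery is taken from \cite{BHH1}, and the statement is analogous to Chernysh's theorem for positive scalar curvature \cite{Ch}. Finally, the possible systems of necks are organized into a semi-simplicial space, in the manner of \cite{GRW}. It is compared with the disc complex in Section \ref{sec:R3} and with the free splitting complex in Section \ref{sec:Out}.

We treat only embedded hypersurfaces of Euclidean space. For $n\geq 3$ and $g\geq 2$, we do not determine the homotopy groups beyond the range of Theorem \ref{thm:Out}.

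\section{Preliminaries}\label{sec:prelims}

A \emph{domain} is a compact smooth submanifold of $\R^{n+1}$ of codimension zero, possibly disconnected. We identify a hypersurface with the domain it bounds. A \emph{family} is a continuous map from a compact polyhedron $S$, and a \emph{deformation} is a homotopy of such maps. Families of functions are continuous in $C^\infty_{\mathrm{loc}}$. Constants are uniform over the family under discussion, and we often omit the parameter $s\in S$. \emph{Equivalence} means weak homotopy equivalence.

Since surgery can disconnect a domain, we consider, for $\bg=(g_1,\dots,g_m)$, the space $\cX(\bg)$ of tuples $(K^1,\dots,K^m)$ of disjoint, connected, two-convex domains of genera $g_1,\dots,g_m$. When $n=2$, we define $\cH(\bg)$ in the same way using arbitrary handlebodies.

We call a function $\rho$ \emph{admissible} if $\tr_\Pi D^2\rho>0$ for every two-plane $\Pi$. Regular sublevel sets of admissible functions are two-convex. To intersect such sets, we use the regularized maximum $M_\eta(t_1,\dots,t_m)$ of \cite[Lemma I.5.18]{De}. This is a smooth convex function whose partial derivatives are non-negative and sum to one. It satisfies $\max t_i\leq M_\eta\leq\max t_i+\eta$. Any variable with $t_j\leq\max t_i-2\eta$ can be omitted from it, and $M_\eta(t)=t$ when a single variable remains. In particular, a regularized maximum of admissible functions is admissible.

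\begin{lemma}[Rounding]\label{lem:round}
Let $f_1,\dots,f_m$ be families of admissible functions, defined on an open subset of $S\times\R^{n+1}$ in which $\{\max f_i\leq 0\}$ is compact. Suppose that, at each zero of $\max f_i$, no convex combination of the gradients of the vanishing $f_i$ is zero. Then, for small $\eta$, the sets $\{M_\eta(f_1,\dots,f_m)\leq 0\}$ form a family of two-convex domains.
\end{lemma}
\begin{proof}
At a zero of $M_\eta(f_1,\dots,f_m)$, its gradient is a convex combination of the gradients of those $f_i$ which lie in $[-3\eta,0]$. By compactness, it is non-zero when $\eta$ is small. Now apply the implicit function theorem.
\end{proof}

The next lemma is well known (cf.\ \cite{HaLa}).

\begin{lemma}\label{lem:defining}
For any family $K_s$ of two-convex domains, there is a family of functions $\rho_s$ on $\R^{n+1}$, admissible on $K_s$ and having $0$ as a regular value, such that $K_s=\{\rho_s\leq 0\}$.
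\end{lemma}
\begin{proof}
Let $u$ be any family of defining functions and set $v:=e^{\Lambda u}-1$. Then
\[
\tr_\Pi D^2v=\Lambda e^{\Lambda u}\left(\tr_\Pi D^2u+\Lambda|(\cd u)^\Pi|^2\right),
\]
where the superscript denotes projection onto $\Pi$. The first term is positive when $\Pi$ is tangent to $\pd K$. Thus, for $\Lambda$ large, $v$ is admissible on $\{-2c\leq v\leq 0\}$ for some $c>0$. Take $\rho:=v$ outside $K$ and $\rho:=M_\eta(v,\eps|x|^2-c)$ in $K$, with $\eps$ and $\eta$ small.
\end{proof}

An admissible Morse function has critical points of index at most one. So, after perturbing $\rho$, we see that $K$ is obtained from any regular sublevel set by attaching handles of index zero and one. Exhausting $\{\rho<t\}$ by such sets, we find that, for connected $K$ and $t\leq 0$,
\begin{equation}\label{eq:inject}
H_1(\{\rho<t\})\to H_1(K)\quad\text{and}\quad\pi_1(O)\to\pi_1(K)\quad\text{are injective}
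\end{equation}
for each component $O$ of $\{\rho<t\}$.

We next recall the intrinsic geometry of two-convex domains. \emph{Geodesics} are locally shortest curves of unit speed. We denote by $\nu$ the outward normal and by $A$ the second fundamental form of the boundary.

\begin{theorem}[Alexander--Berg--Bishop \cite{ABB87,ABB93}; see also \cite{AKP}]\label{thm:ABB}
Let $W\subset\R^{n+1}$ be a smooth submanifold with boundary, of codimension zero, equipped with its length metric.
\begin{enumerate}
\item Its geodesics $\sigma$ are $C^{1,1}$ and are straight in the interior. At almost every time spent on $\pd W$, they satisfy $A(\sigma',\sigma')\leq 0$ and $\sigma''=-A(\sigma',\sigma')\nu$.
\item If $\kappa_2>0$ on $\pd W$, then $W$ is locally $\mathrm{CAT}(0)$.
\end{enumerate}
\end{theorem}

We will also use the following facts from \cite[Chapters II.2 and II.4]{BH}. The universal cover of a compact, locally $\mathrm{CAT}(0)$ length space is $\mathrm{CAT}(0)$. In it, closed, connected, locally convex sets are convex, and the distance to such a set is a convex function.

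Finally, we record two topological observations.

\begin{lemma}\label{lem:criterion}
Let $j:\mathcal A\to\mathcal B$ and $r:\mathcal B\to\mathcal C$ be maps such that $r\circ j$ is an equivalence. Suppose that every family in $\mathcal B$ can be deformed to one which factors through $j$. Then $j$ and $r$ are equivalences.
\end{lemma}
\begin{proof}
The image of $j$ meets every component, so $r$ is onto on all homotopy groups. If $f:S^k\to\mathcal B$ is homotopic to $j\circ f'$ and $r\circ f$ is null-homotopic, then $f'$ is null-homotopic, and hence so is $f$.
\end{proof}

Given a simplicial complex $\Delta$, let $N_p(\Delta)$ be the set whose elements consist of
\begin{itemize}
\item[--] a sequence $(v_0,\dots,v_p)$ of vertices spanning a simplex, repetitions being allowed;
\item[--] a sign for each index $i$; and
\item[--] for each vertex $v$, a linear order on $\{i:v_i=v\}$.
\end{itemize}
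Deleting entries makes $N_\bullet(\Delta)$ a semi-simplicial set.

\begin{lemma}\label{lem:comb}
If $\Delta$ is contractible, then so is the realization $|N_\bullet(\Delta)|$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a closed simplex and $v$ one of its vertices. Prepending a positively signed copy of $v$, placed first in its linear order, is an extra degeneracy of $N_\bullet(\Sigma)$. So $|N_\bullet(\Sigma)|$ is contractible \cite[Lemma 1.12]{ERW}. Since $N_\bullet(\Sigma)\cap N_\bullet(\Sigma')=N_\bullet(\Sigma\cap\Sigma')$, the nerve theorem gives $|N_\bullet(\Delta)|\simeq\Delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:tori}}\label{sec:low}

We first show that a two-convex domain can be cut down by an intrinsically convex function without creating singularities. We allow non-compact $W$, since this will be needed in the next section.

\begin{lemma}[Truncation]\label{lem:trunc}
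Let $\rho_s$ be a family of functions and $\cW$ a relatively open subset of $\{\rho\leq 0\}\subset S\times\R^{n+1}$, with fibres $W_s$. Suppose that, on $W_s$, the function $\rho_s$ is admissible and has $0$ as a regular value. Let $F:\cW\to[0,\infty)$ be continuous, and suppose that, for some $\Lambda<\infty$,
\begin{enumerate}
\item $\{F\leq 2\}$ is compact;
\item each $F_s$ is $\Lambda$-Lipschitz and convex along the geodesics of $W_s$; and
\item each point of $\{F_s\leq 2\}$ is joined to a zero of $F_s$ by a geodesic of length at most $\Lambda$.
\end{enumerate}
Set $G:=F^\eps+\eps|x|^2-1$, where $F^\eps$ is the mollification of $F$ in $x$ at scale $\eps$. If $a$, $\eps$ and $\eta$ are chosen sufficiently small, in this order, then the sets
\[
K'_s:=\{x\in W_s:F\leq\tfrac32,\ \rho\leq-a,\ M_\eta(\rho+a,G)\leq 0\}
\]
form a family of two-convex domains. They agree with $\{\rho\leq-a\}$ where $F\leq\frac12$.
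\end{lemma}
\begin{proof}
Since segments are geodesics, $F_s$ is locally convex in the usual sense in the interior of $W_s$. Let $\xi$ be a subgradient of $F_s$ at an interior point $x$ with $\frac12\leq F(x)\leq\frac32$, and let $\sigma$ be a geodesic from $x$ as in (3). Its length lies between $\frac1{2\Lambda}$ and $\Lambda$, so convexity yields
\begin{equation}\label{eq:subgrad}
\inner{\xi}{\sigma'(0)}\leq-\frac1{2\Lambda}\,.
\end{equation}
In particular, $\xi\neq 0$. Since $\sigma$ stays in $\{F\leq 2\}$, Theorem \ref{thm:ABB} gives $|\sigma''|\leq C$. If $\rho(x)=-a$ with $a$ small, then
\[
0\geq\rho(\sigma(\sqrt a))\geq-a+\sqrt a\inner{\cd\rho(x)}{\sigma'(0)}-Ca\,,
\]
so that $\inner{\cd\rho(x)}{\sigma'(0)}\leq C\sqrt a$. Moreover, $|\xi|\leq\Lambda$ and $|\cd\rho(x)|\geq C^{-1}$. Comparing with \eqref{eq:subgrad}, we find that $\xi$ is not a negative multiple of $\cd\rho(x)$ once $a$ is small enough.

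Fix such an $a$. For small $\eps$, the function $G$ is defined and has positive definite Hessian near the compact set $\{F\leq\frac32,\ \rho\leq-a\}$, and satisfies $|G+1-F|<\frac18$ there. If $\eps_j\to0$ and $(s_j,x_j)\to(s,x)$ in this set, then every limit of the corresponding gradients $\cd G(x_j)$ is a subgradient of $F_s$ at $x$, since the functions $G$ are convex and converge uniformly near $x$. Thus, for $\eps$ small, $\cd G\neq0$ on $\{G=0\}$, and $\cd G$ is not a negative multiple of $\cd\rho$ on $\{G=0,\ \rho=-a\}$. Now apply Lemma \ref{lem:round}.
\end{proof}

Next, we assign a \emph{core} to each connected two-convex domain $K$ of genus at most one. In genus zero, $K$ is a compact $\mathrm{CAT}(0)$ space, and the core is its circumcentre \cite[Proposition II.2.7]{BH}. In genus one, it is provided by the following lemma.

\begin{lemma}\label{lem:core}
A two-convex domain of genus one contains exactly one closed geodesic which generates its fundamental group, and this geodesic is embedded.
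\end{lemma}
\begin{proof}
Such geodesics exist by minimizing length. They are the quotients of the axes of a generator of the deck group. Each axis is invariant under the whole deck group, so the quotient is embedded.

Two distinct axes would bound a flat strip \cite[Theorems II.6.8 and II.2.13]{BH}. Its projection $\sigma(u,v)$ to $K$ is Lipschitz and takes lines to geodesics. By Theorem \ref{thm:ABB} and the theorems of Rademacher and Fubini, at almost every point of $\sigma^{-1}(\pd K)$ the vectors $\sigma_u$ and $\sigma_v$ are orthonormal, tangent to $\pd K$, and satisfy $A(\sigma_u,\sigma_u)+A(\sigma_v,\sigma_v)\leq0$. By \eqref{eq:2C}, this set must have measure zero. But then almost every complete line of the strip maps to a straight line, which is impossible since $K$ is compact.
\end{proof}

The core depends continuously on $K$, where curves carry the $C^1$ topology. Indeed, nearby domains are related by diffeomorphisms close to the identity, the core is the unique solution of a minimization problem, and geodesics have uniformly bounded curvature.

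Suppose that $g_i\leq1$ for all $i$. Let $\cL(\bg)$ be the space of tuples $c$ of disjoint points (where $g_i=0$) and smooth, unparametrized, embedded closed curves (where $g_i=1$). Choose a continuous function $\tau_0>0$ on $\cL(\bg)$ such that, for $\tau<\tau_0(c)$, the $\tau$-neighbourhood $j(c,\tau)$ of $c$ is a two-convex tubular neighbourhood. Set $\cL^+(\bg):=\{(c,\tau):0<\tau<\tau_0(c)\}\simeq\cL(\bg)$. Theorem \ref{thm:tori} is the case $\bg=(1)$ of the following statement.

\begin{prop}\label{prop:low}
If $g_i\leq 1$ for all $i$, then $j:\cL^+(\bg)\to\cX(\bg)$ is an equivalence.
\end{prop}
\begin{proof}
Taking cores defines a map $r$ from $\cX(\bg)$ to the $C^1$ version of $\cL(\bg)$. As $\tau\to0$, the smallest principal curvature of $j(c,\tau)$ stays bounded below. So its closed geodesics have bounded curvature and are no longer than the corresponding curves of $c$. They therefore converge to these curves in $C^1$, locally uniformly in $c$. Hence $r\circ j$ is homotopic to the map $(c,\tau)\mapsto c$, which is an equivalence by smoothing. By Lemma \ref{lem:criterion}, it remains to deform a given family into the image of $j$. The deformation will take place inside each component, so we may treat a single component $K=\{\rho\leq0\}$, with $\rho$ as in Lemma \ref{lem:defining}.

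Let $\sigma$ be the core and $d$ the intrinsic distance to it. Then $d$ is convex along geodesics. Fix a small $\delta>0$ and apply Lemma \ref{lem:trunc} to $F=td/\delta$, with $t\in[0,1]$ as an additional parameter and $a\ll\delta$. This deforms $\{\rho\leq-a\}$, and hence $K$, to a domain $K'\subset\{d\leq\frac32\delta\}$ with defining function $f:=M_\eta(\rho+a,G)$.

To round off $K'$, we push the core into its interior. The function $|\cd\rho|^2-\rho$ has a positive lower bound on $K$. Thus, for a small fixed $c_1>0$, Taylor's theorem shows that $\sigma-c_1\delta\cd\rho(\sigma)$ lies in $\{\rho\leq-2c_0\delta,\ d\leq\delta/8\}$, where $c_0>0$ is independent of $\delta$. In genus one, we smooth this curve by convolution with an even kernel in the arclength of $\sigma$. We obtain a point or smooth curve $c$ in $\{\rho\leq-c_0\delta,\ d\leq\delta/4\}$. Its curvature is bounded and its normal injectivity radius is bounded below, independently of $\delta$. So, for $\delta$ small, $u:=\dist(\cdot,c)^2$ is smooth and admissible on $K'$.

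Given $x\in K'$, let $x'$ be the nearest point of $c$ and set $w:=x-x'$. Then $|w|\leq2\delta$. If $\rho(x)\geq-2a$, then
\[
\inner{\cd\rho(x)}{w}\geq\rho(x)-\rho(x')-C\delta^2>0\,.
\]
Moreover, for $t\in[0,1]$,
\[
\rho(x'+tw)\leq-(1-t)c_0\delta-ta+Ct(1-t)\delta^2\leq-a\,.
\]
So $G$ is defined and convex on the segment from $x'$ to $x$. Since $G(x')\leq-\frac12$, we find $\inner{\cd G(x)}{w}>0$ whenever $G(x)\geq-\frac14$. We conclude that $\inner{\cd f}{w}>0$ on $\pd K'$. Since $\cd u=2w$, Lemma \ref{lem:round} applies to $f$ and $u-t$ as $t$ decreases from $5\delta^2$ to a small positive number $\tau^2$. This deforms $K'$ to $j(c,\tau)$.
\end{proof}

\section{Finding necks in a family}\label{sec:necks}

Fix an even smooth function $\zeta$ with $\zeta=1$ on $[0,\frac14]$, $\zeta'<0$ on $(\frac14,\frac12)$ and $\zeta=0$ on $[\frac12,\infty)$. Fix also $\mu\in(0,\frac1{16})$ with $\mu|\zeta''|<1$.

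A \emph{box} of size $r$ is a set $Q=\{|y|\leq r,\ |z|\leq r\}$, where $(y,z)\in\R^n\times\R$ are Euclidean coordinates. We regard the orientation of the $z$-axis as part of the box. It is a \emph{neck} of a domain $K$ if $K\cap Q=\{|y|^2\leq\varphi(z)\}$ for a smooth even function $\varphi$, the \emph{profile}, which satisfies
\begin{equation}\label{eq:profile}
0<\varphi<\mu r^2\,,\qquad z\varphi'\geq0\qquad\text{and}\qquad\varphi''<1\,.
\end{equation}
Note that $|y|^2-\varphi(z)$ is admissible whenever $\varphi''<2$. The disc $K\cap Q\cap\{z=0\}$ is the \emph{waist} of the neck. To adjust profiles, we will use an even smooth function $\psi$ such that
\begin{equation}\label{eq:psi}
\begin{gathered}
\psi=0\ \text{near}\ 0\,,\qquad\psi=z^2\ \text{for}\ |z|\geq\tfrac12\,,\\
0\leq\psi\leq z^2\,,\qquad z\psi'\geq0\,,\qquad\psi''<2+\eps\,.
\end{gathered}
\end{equation}
For any $\eps>0$, such a function is obtained by multiplying $z^2$ by a logarithmic cut-off.

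Let $K$ be connected and of genus $g\geq 1$. We call a path connected set $C\subset K$ \emph{full} if $H_1(C)\to H_1(K)$ is onto. A neck is \emph{essential} if the complement of its waist in $K$ has no full component.

Let $\cX_p(\bg)$ be the space of tuples in $\cX(\bg)$ equipped with $p+1$ ordered, disjoint necks of $K^1\cup\dots\cup K^m$, each of which is an essential neck of $K^1$. Forgetting necks makes $\cX_\bullet(\bg)$ a semi-simplicial space, and defines a map $|\cX_\bullet(\bg)|\to\cX(\bg)$. We define $\cH_\bullet(\bg)$ in the same way. The purpose of this section is to prove the following.

\begin{prop}\label{prop:necks}
If $g_1\geq1$, then every family in $\cX(\bg)$ can be deformed to one which lifts to $|\cX_\bullet(\bg)|$.
\end{prop}

The deformation takes place inside $K^1$, so we ignore the other components. We write $K_s=\{\rho_s\leq0\}$ for $K^1_s$, with $\rho_s$ as in Lemma \ref{lem:defining}, and $g$ for $g_1$.

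\subsection{Slices and dead ends}
Set
\[
t^*(s):=\inf\{t:\{\rho_s<t\}\ \text{has a full component}\}\,.
\]
Every full open set contains a compact full set. It follows that $t^*$ is negative and continuous, and that $\{\rho_s<t^*(s)\}$ has no full component. By \eqref{eq:inject}, for $t^*(s)<t\leq0$ there is exactly one full component $O(s,t)$, and $H_1(O(s,t))\cong H_1(K_s)$.

Let $\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of $D^2\rho$. Consider the compact set
\[
Z:=\{(s,x):x\in K_s,\ \cd\rho_s(x)=0,\ \lambda_1\leq0\}\,.
\]
All other critical points in $K_s$ are non-degenerate minima. By admissibility, there is a constant $\theta\in(0,1)$ such that
\begin{equation}\label{eq:theta}
0\leq-\lambda_1<\theta\lambda_2\quad\text{on}\ Z\,.
\end{equation}
In particular, $\lambda_1$ is simple near $Z$. Denote its eigenline by $\ell$. The \emph{ridge} is the set of points, in a small fixed open neighbourhood of $Z$, at which $\cd\rho\in\ell$. At a point of $Z$, the differential of the component of $\cd\rho$ orthogonal to $\ell$ is onto and has kernel $\ell$. So, for each $s$, the ridge is a smooth curve, which varies continuously with $s$ and is tangent to $\ell$ at the points of $Z$.

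For $c$ on the ridge, let $P(c)$ be the closed flat $n$-disc of radius $r_0$ which is centred at $c$ and orthogonal to $\ell(c)$. Choosing first $r_0$ and then the neighbourhood of $Z$ small, we can arrange the following, for some $\delta_0>0$.
\begin{itemize}
\item[--] For each $s$, the discs $P(c)$ lie in $\inte K_s$ and are pairwise disjoint. Their union $P(I)$ over a compact arc $I$ of the ridge is diffeomorphic to $I\times D^n$. We call it a \emph{sleeve}.
\item[--] The restriction of $\rho$ to $P(c)$ is strictly convex, has its minimum at $c$, and is at least $\rho(c)+\delta_0$ on $\pd P(c)$.
\end{itemize}
Indeed, this follows from the inverse function theorem in balls of uniform size about the points of $Z$, and two discs can only meet if their centres lie in one such ball.

If $\rho(c)<t<\rho(c)+\delta_0$, we call $D(c):=P(c)\cap\{\rho<t\}$ a \emph{slice}. Its closure is a convex disc which meets $\{\rho=t\}$ transversally. We will only consider arcs $I$ and levels $t$ for which $t<\rho+\delta_0$ on $I$. Then $\{\rho\leq t\}$ misses the lateral boundary of $P(I)$.

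A slice $D\subset O:=O(s,t)$ is \emph{essential} if $O\setminus D$ has no full component. Otherwise, since $H_1(O)$ has rank $g$, the slice separates $O$ into a full side and a side with $H_1=0$. We call the latter a \emph{dead end}. Its fundamental group is a free factor of $\pi_1(O)$, which is free by \eqref{eq:inject}. So dead ends are simply connected. The full sides of two slices cannot be disjoint, for then $H_1(O)$ would have rank at least $2g$. So any two dead ends are nested or disjoint. Note also that a slice contained in a dead end is inessential.

For $e=(s,t)$ with $t^*(s)<t\leq0$, let $W_e$ be the union of $O(s,t)$ with those of its boundary points which are regular points of $\rho_s$. This is a manifold with two-convex boundary, and the union of the sets $\{e\}\times W_e$ is relatively open in $\{\rho_s\leq t\}$. A \emph{trimming} of $W_e$ is a \emph{compact} set obtained from it by cutting off finitely many dead ends along the closures of their slices. Trimmings are full, and any finite intersection of trimmings is a trimming.

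\begin{lemma}[Trimming]\label{lem:trim}\mbox{}
\begin{enumerate}
\item Every compact subset of $W_e$ lies in the relative interior of a trimming.
\item Every trimming of $W_{e_0}$ extends to a continuous family $C_e$ of trimmings of $W_e$, for $e$ near $e_0$.
\item For such a family, the intrinsic distance to $C_e$ is continuous in $(e,x)$ and convex along the geodesics of $W_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The compact set $\overline O\setminus W_e$ consists of critical points $x$ with $\rho(x)=t$ which are not local minima. They lie on the ridge, and $P(x)\cap\{\rho\leq t\}=\{x\}$. So there is an arc $I$, with $x$ in its interior, whose sleeve misses the given compact set. The components of $P(I)\cap\{\rho<t\}$ are contractible, and correspond to the components of $I\cap\{\rho<t\}$. A component which reaches neither end of $I$ is a component of $\{\rho<t\}$, and so misses $O$. No component reaches both ends, since $\rho(x)=t$. A component which reaches one end either misses $O$ or consists of a slice and its dead end. Now cover $\overline O\setminus W_e$ by the interiors of finitely many such sleeves and cut off all of these dead ends.

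(2) A trimming is a compact manifold with corners, bounded by a regular part of $\{\rho=t\}$ and by discs $P(c_j)$ transverse to it. Continuing the points $c_j$ along the ridge, we obtain nearby manifolds with corners $C_e$. These are still full. So the slices which bound $C_e$ are inessential, and $C_e$ is the complement of their dead ends.

(3) A path which leaves a trimming must return through the same convex disc. So shortest paths between points of a trimming stay inside it. In particular, trimmings are locally convex and, by Theorem \ref{thm:ABB}, locally $\mathrm{CAT}(0)$. By (1) and (2), the distance to $C_e$ can be computed locally inside a larger continuous family of trimmings $C'_e$. This proves continuity. Since dead ends are simply connected, $\pi_1(C_e)\to\pi_1(C'_e)$ is an isomorphism. So the preimage of $C_e$ in the universal cover of $C'_e$ is connected and locally convex, and the distance to it is convex.
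\end{proof}

Next, we show that an essential neck is what pinches at the level $t^*$.

\begin{lemma}[Essential sleeves]\label{lem:sleeve}
Let $s_0\in S$ and $t_0:=t^*(s_0)$. There is a point $(s_0,x_0)\in Z$ with $\rho_{s_0}(x_0)=t_0$, and a continuous family of ridge arcs $I_s$ with $x_0$ in the interior of $I_{s_0}$, such that the following holds. For all $(s,t)$ near $(s_0,t_0)$ with $t>t^*(s)$, and all $c\in I_s$, the set $P(c)\cap\{\rho_s<t\}$ is an essential slice.
\end{lemma}
\begin{proof}
We work first at $s=s_0$. Cover the points of $Z$ at level $t_0$ by the interiors of finitely many short sleeves, each centred at such a point. The remaining critical points at this level are finitely many non-degenerate minima. Surround these by small open balls, and let $U$ be the union of the open sleeves and balls. The time-one map of the flow of $-\cd\rho$ takes the compact set $\{\rho\leq t_0\}\setminus U$ into $\{\rho<t_0\}$. Choose $t_1>t_0$ so close to $t_0$ that the same is true of $\{\rho\leq t_1\}\setminus U$, and that $O_1:=O(s_0,t_1)$ misses the balls.

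We claim that an end disc of one of the sleeves contains an essential slice of $O_1$. If not, remove from $O_1$ all slices in the end discs, together with their dead ends. What remains is a full set $C$ which misses the boundary of every sleeve. Since sleeves are contractible, $C$ is not contained in one, and hence misses $U$. But then the flow takes $C$ to a full subset of $\{\rho<t_0\}$, which is impossible.

Let $P(I)$ be such a sleeve and $x_0$ its centre. Then $\rho<t_1$ on all of $I$, for otherwise the essential slice would cut off a contractible set. Let $I_s$ be a continuation of a smaller arc about $x_0$. For $s$ near $s_0$ and $c\in I_s$, the disc $P(c)\cap O_1$ is ambient isotopic in $O_1$ to the essential slice. It therefore meets every full subset of $O_1$. Since $O(s,t)\subset O_1$ for $(s,t)$ near $(s_0,t_0)$, the disc $P(c)$ meets every full subset of $O(s,t)$. This is the assertion.
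\end{proof}

\subsection{Proof of Proposition \ref{prop:necks}}
We begin by choosing the positions of the necks. Given a ridge point $c$, take coordinates $(y,z)$ centred at $c$ with $z$-axis $\ell(c)$, and consider the admissible function
\[
h_c:=|y|^2-\theta z^2\,.
\]
In the setting of Lemma \ref{lem:sleeve}, Taylor's theorem and \eqref{eq:theta} show that $h_{x_0}<0$ at all points of $\{\rho_{s_0}\leq t_0\}\setminus\{x_0\}$ close to $x_0$. So, after shortening the arcs, the following hold for all $(s,t)$ near $(s_0,t_0)$ and all $c\in I_s$ near $x_0$:
\begin{enumerate}
\item[(a)] $h_c<0$ on the part of $\{\rho_s\leq t\}$ in the two end discs of $P(I_s)$;
\item[(b)] $h_c$ is convex on each disc of $P(I_s)$, and negative on $I_s\setminus\{c\}$.
\end{enumerate}
Finitely many of these neighbourhoods cover $S$. Choose $\delta>0$, with $t^*+\delta<0$, so that (a), (b) and the conclusion of Lemma \ref{lem:sleeve} hold on them for $t^*(s)<t\leq t^*(s)+\delta$.

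\begin{claim}
There is a finite open cover $\{U_\alpha\}$ of $S$, with continuous choices over $\overline U_\alpha$ of arcs $I_\alpha$ and interior points $c_\alpha\in I_\alpha$ as above, such that $c_\alpha\neq c_\beta$ on $\overline U_\alpha\cap\overline U_\beta$ for $\alpha\neq\beta$.
\end{claim}
\begin{proof}
Embed $S$ in some $\R^k$. Over each of the original neighbourhoods, choose $5^k$ continuous candidates for $c$ which are uniformly separated from each other. Cover $S$ by the doubles of the cubes of a grid. Take the grid so fine that each closed double meets $S$ inside one of the neighbourhoods, and the candidates oscillate on it by less than a third of the least separation. Each closed double meets fewer than $5^k$ others, and the choice made for any one of these rules out at most one of its candidates. So the choices can be made one at a time.
\end{proof}

Next, we shrink the domains to the level $t^*+\delta$. The parameter space is now
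\[
E:=\{(s,t):t^*(s)+\delta\leq t\leq0\}\cong S\times[0,1]\,.
\]
By Lemma \ref{lem:trim}, there is a finite partition of unity $\{\chi_i\}$ on $E$, with families of trimmings $C^i_e$ defined near the supports of the $\chi_i$. For $t$ near $0$, the set $W_e$ is compact, and we use only the trimming $W_e$ itself. Set
\[
F_e:=\Lambda_0\sum_i\chi_i(e)\dist_{W_e}(\cdot,C^i_e)\,.
\]
This function is continuous, uniformly Lipschitz and convex along geodesics. Since $\max_i\chi_i$ is bounded below, the set $\{F\leq2\}$ is compact when $\Lambda_0$ is large. Locally in $e$, it is contained in a family of trimmings, and these have bounded diameter. Finally, $F_e$ vanishes on a trimming.

So Lemma \ref{lem:trunc} applies to the functions $\rho_s-t$, and we take $a<\delta$. At $t=0$, it yields $\{\rho_s\leq-a\}$, which is joined to $K_s$ through regular sublevel sets. At $t=t^*(s)+\delta$, it yields a family of full domains $K'_s\subset O(s,t^*(s)+\delta)$. Essential slices do not lie in dead ends, so $F$ vanishes on them. Thus, setting $t':=t^*+\delta-a$,
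\[
K'\cap P(I_\alpha)=\{\rho\leq t'\}\cap P(I_\alpha)\quad\text{and}\quad\rho<t'\ \text{on}\ I_\alpha\,.
\]

We now pinch the necks. Choose compact sets $V_\alpha\subset U_\alpha$ whose interiors cover $S$. Given a small $\tau>0$, choose continuous functions $T_\alpha(s,u)\geq\tau$, $u\in[0,1]$, which equal $\tau$ on $V_\alpha\times\{1\}$, and equal a large constant when $u=0$ or $s$ is outside a compact subset of $U_\alpha$. In the sleeves, replace the defining function $\rho-t'$ of $K'$ by the regularized maximum of $\rho-t'$ and the functions $h_{c_\alpha}-T_\alpha$. The latter function is used only in $P(I_\alpha)$. By (a), it drops out of the regularized maximum near $\pd P(I_\alpha)$ wherever that maximum is close to zero.

If $x\in P(c)$, then, by (b), all of the functions in use at $x$ are convex on $P(c)$ and negative at $c$. So those which vanish at $x$ have positive derivative in the direction $x-c$. By Lemma \ref{lem:round}, we obtain a deformation of $K'$ through two-convex domains. Call the result $K''$.

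Let $s\in V_\alpha$. At $c_\alpha$, the function $\rho-t'$ is negative, and so is every $h_{c_\beta}$, $\beta\neq\alpha$, which is in use there. By compactness, there is a radius $r_1>0$, independent of $\tau$, such that the balls $B_{2r_1}(c_\alpha)$ with $s\in V_\alpha$ are disjoint and
\[
K''\cap B_{2r_1}(c_\alpha)=\{|y|^2\leq\theta z^2+\tau\}\cap B_{2r_1}(c_\alpha)\,.
\]
Take $\psi$ as in \eqref{eq:psi} with $\theta\psi''<2$, and deform the profile $\theta z^2+\tau$ linearly to $\theta r_1^2\psi(z/r_1)+\tau$. We damp this deformation in $s$, so that it is supported in the interior of $V_\alpha$ and is completed over compact sets $V'_\alpha$ whose interiors still cover $S$. The new profile equals $\tau$ on an interval which is independent of $\tau$. So, for $\tau$ small and $s\in V'_\alpha$, a box $Q_\alpha(s)$ of fixed size about $c_\alpha(s)$ is a neck.

The intersection of the domain with $P(c_\alpha)$ is convex, and hence equal to the waist. A full set missing the waist would therefore miss an essential slice. So the neck is essential. Ordering the indices $\alpha$ and using a partition of unity supported in the sets $V'_\alpha$ as barycentric coordinates, we obtain the required map $S\to|\cX_\bullet(\bg)|$. \qed

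\section{Surgery on families}\label{sec:surgery}

To perform surgery on a neck of size $r$, we replace its profile $\varphi$ by $\varphi-\mu r^2\zeta(z/r)$. By \eqref{eq:profile}, this function has exactly two zeros, both simple, and its second derivative is less than $2$. So surgery yields a smooth domain $L$, which is two-convex if the original domain $K$ was. We record the surgery by the segment $\gamma$ of the axis which joins the two new caps. The inclusion $L\cup\gamma\subset K$ is a homotopy equivalence.

Let $\cY_p(\bg)$ be the space of pairs $(L,\gamma)$ of the following kind. Here $L$ is a two-convex domain, and $\gamma=(\gamma_0,\dots,\gamma_p)$ consists of disjoint, oriented, smooth arcs which meet $L$ precisely at their end points, and do so orthogonally. The components of $L\cup\gamma$ are ordered and have first Betti numbers $g_1,\dots,g_m$. All of the arcs lie in the first component and are essential, meaning that deleting any one of them leaves no full component. When $n=2$, we define $\cY^{\cH}_p(\bg)$ in the same way, allowing $L$ to be any disjoint union of handlebodies.

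\begin{prop}\label{prop:surgery}
The surgery maps $\beta:\cX_p(\bg)\to\cY_p(\bg)$ and $\beta:\cH_p(\bg)\to\cY^{\cH}_p(\bg)$ are equivalences.
\end{prop}

We give the proof for $\cX_p$. For $\cH_p$, simply omit all references to admissibility and two-convexity.

The inverse of $\beta$ thickens the arcs. By \emph{gluing data} for $(L,\gamma)$ we mean
\begin{enumerate}
\item[(i)] a prolongation $\hat\gamma$ of the arcs a short distance into the interior of $L$;
\item[(ii)] a function $\rho$ with $L=\{\rho\leq0\}$, for which $0$ is a regular value, which is admissible on $\pd L$, and whose gradient is tangent to $\hat\gamma$ along $\hat\gamma$;
\item[(iii)] a smooth function $q\geq0$ which equals $\dist(\cdot,\hat\gamma)^2$ near $\gamma$, is positive outside $\gamma\cup\inte L$, and equals $1$ outside a compact set; and
\item[(iv)] disjoint boxes $Q_i$ which miss $L$ and meet $\gamma$ precisely in their axes, the axis of $Q_i$ being an oriented subarc of $\gamma_i$. We require that $\rho$ be an even function of $z$ in each box, and that $\cd\rho\neq0$ on $\gamma$ except at the centres of the boxes.
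\end{enumerate}
Set
\begin{equation}\label{eq:Phi}
\Phi_{\eta,b}:=\rho+\frac\eta2\log(q+b^2)\,,\qquad b\in[0,1]\,,
\end{equation}
where $\log0=-\infty$. The following lemma, which is proved in the appendix, is an explicit version of the gluing construction of \cite{BHH1}.

\begin{lemma}[String lemma]\label{lem:string}
Consider a family of pairs $(L,\gamma)$ with data \textup{(i)--(iii)}. As $\eta\to0$, the zero set of $\Phi_{\eta,b}$ accumulates only on $\pd L\cup\gamma$, uniformly in $b$. For small $\eta$ and all $b\in[0,1]$, the function $\Phi_{\eta,b}$ has non-zero gradient and two-convex level set at each of its zeros, except at critical points of $\rho$ which lie on $\gamma$.
\end{lemma}

In particular, $\{\Phi_{\eta,0}\leq0\}$ is a two-convex domain. In $Q_i$, it has the profile $e^{-2\rho(z)/\eta}$, which satisfies \eqref{eq:profile} for small $\eta$. We denote this domain with necks by $\alpha(L,\gamma)$. Its dependence on the data and on $\eta$ is continuous.

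\begin{proof}[Proof of Proposition \ref{prop:surgery}]
The proof consists of three claims.

\begin{claim}\label{claim:data}
After a deformation, every family in $\cY_p(\bg)$ admits gluing data. If data are given over a subpolyhedron, then the family and the data can be left unchanged there.
\end{claim}
\begin{proof}
Choose an interior point of each arc. Near it, the arc is a graph over its tangent line, and we straighten the arc by cutting off the graph function. Small boxes about these points can then be chosen, as can the prolongations. These choices are unique up to contractible choice, since boxes and prolongations may be shrunk and prolongations may be interpolated as graphs.

The conditions on $\rho$ and $q$ are now convex, so it suffices to satisfy them locally in the parameter. This is clear for $q$. Near an end point of an arc, use Fermi coordinates $(y,z)$ along $\hat\gamma$. Then $L=\{z\leq v(y)\}$ with $Dv(0)=0$, and we take $\rho=z-v(y)$. Extend $\rho$ along the arc, with vanishing normal derivatives, so that it increases strictly up to the centre of the box and satisfies (iv). Then extend it to a global defining function. Replacing $\rho$ by $e^{\Lambda\rho}-1$ makes it admissible on $\pd L$, as in Lemma \ref{lem:defining}, and preserves the other conditions.
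\end{proof}

\begin{claim}\label{claim:ba}
There is a path from $\beta\alpha(L,\gamma)$ to $(L,\gamma)$ which depends continuously on $(L,\gamma)$, the data and $\eta$.
\end{claim}
\begin{proof}
For $b\in[0,1]$, let $L_b$ equal $\{\Phi_{\eta,b}\leq0\}$ outside the boxes, and
\[
\{|y|^2\leq e^{-2\rho(z)/\eta}-b^2-\mu r^2\zeta(z/r)\}
\]
inside them. The right hand side is negative at $z=0$, has non-zero derivative elsewhere, and has second derivative less than $2$. Together with Lemma \ref{lem:string} and (iv), this shows that $L_b$ is a path of two-convex domains. By (ii) and (iv), the sets $\gamma_i\setminus\inte L_b$ are arcs which meet $L_b$ orthogonally. At $b=0$, we have $\beta\alpha(L,\gamma)$. At $b=1$, the arcs are the original ones and \eqref{eq:Phi} is smooth. So we can finish by letting $\eta$ decrease to zero.
\end{proof}

\begin{claim}\label{claim:ab}
Every family in $\cX_p(\bg)$ can be deformed to one of the form $\alpha(L,\gamma)$.
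\end{claim}
\begin{proof}
We first make the necks cylindrical. Scale each box to size one, and choose $\mu'<\mu$ with $\varphi<\mu'$. Replace $\varphi$ by the regularized minimum $-M_\eta(-\varphi,-\mu'\psi-t)$, where $t$ decreases from $1$ to a small $\tau\gg\eta$. This preserves \eqref{eq:profile} and does not change $\varphi$ near $z=\pm1$. The final profile is at most $\mu'z^2+\tau$, and equals $\tau$ on an interval $[-r_1,r_1]$ which is independent of $\tau$. So, for small $\tau$, the box remains a neck while its size shrinks to $r_1$. After scaling again, we may assume that
\[
K\cap Q=\{|y|^2\leq\tau\}\,,\qquad r=1\,,\qquad\tau<\mu/16\,.
\]
Let $(L,\gamma)$ be the result of surgery on these necks. We keep their coordinates, but shrink the marked boxes to the concentric boxes $Q'$ of size $\frac14$. These are still necks.

Choose a defining function $\rho^0$ for $K$ which is admissible on $\pd K$ and equals $|y|^2-\tau$ on $\{|y|,|z|\leq\frac34\}$. (Take any defining function with the latter property. Then add to it, near $\pd K$, a large multiple of its square, cut off near these regions.) For $t\in[0,1]$, set
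\[
\rho^t:=\rho^0+t\mu\zeta(z)\zeta(|y|)\,,
\]
so that $L=\{\rho^1\leq0\}$. Prolong $\gamma$ along the axes. Choose $q$ as in (iii), equal to $|y|^2$ on $Q'':=\{|y|\leq\frac14,\ |z|\leq\frac9{16}\}$ and positive off the axes.

Consider the domains $\{\rho^t+\frac\eta2\log q\leq0\}$. For $t=0$, they converge smoothly to $K$ as $\eta\to0$. For small fixed $\eta>0$, they are independent of $t$ outside $Q''$. In $Q''$, their defining function is
\[
|y|^2-\tau+t\mu\zeta(z)+\eta\log|y|\,,
\]
which has positive derivative in $|y|$. Its level sets are two-convex by \eqref{eq:trace} and \eqref{eq:omega} below, since $\rho^t$ is admissible in $Q''$ and, by rotational symmetry, $\omega=0$. In $Q'$, the domains are round cylinders of squared radius at most $\tau+o(1)<\mu/16$. So we have a deformation in $\cX_p(\bg)$ from $K$ to $\{\rho^1+\frac\eta2\log q\leq0\}$.

Now $\rho^1$ satisfies (ii). Join it linearly to a function which satisfies both (ii) and (iv) for the boxes $Q'$. By Lemma \ref{lem:string}, the corresponding domains $\{\Phi_{\eta,0}\leq0\}$ are two-convex for small $\eta$. In $Q'$, each of the interpolating functions has the form $k|y|^2+v(z)$, where $k\geq0$ and $v$ is positive, even and non-increasing in $|z|$. The profile solves $k\varphi+\frac\eta2\log\varphi=-v$. It is therefore even, non-decreasing in $|z|$, and tends to zero in $C^2$ as $\eta\to0$. So $Q'$ remains a neck, and we arrive at $\alpha(L,\gamma)$.
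\end{proof}

By Claims \ref{claim:data} and \ref{claim:ba}, $\beta$ is onto on path components and on homotopy groups based at points of the form $\alpha(L,\gamma)$. By Claim \ref{claim:ab}, every component contains such a point. Suppose now that $f:S^k\to\cX_p(\bg)$ is a family for which $\beta f$ is null-homotopic. By Claim \ref{claim:ab}, we may assume that $f=\alpha f'$. By Claim \ref{claim:ba}, $f'$ extends over the disc. By Claim \ref{claim:data}, so do its gluing data. Decreasing $\eta$ and applying $\alpha$, we find that $f$ is null-homotopic.
\end{proof}

In the next two sections, we argue by induction on the pair
\begin{equation}\label{eq:complexity}
\Big(\max_ig_i\,,\ \#\{i:g_i=\max_jg_j\}\Big)\,,
\end{equation}
ordered lexicographically. We may assume that $g_1=\max_ig_i$. If $(L,\gamma)\in\cY_p(\bg)$, then each component of $L$ which meets $\gamma$ has genus less than $g_1$, because the arcs are essential. So $L$ is covered by the inductive hypothesis.

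\section{Proof of Theorem \ref{thm:R3} and Corollary \ref{cor:R3}}\label{sec:R3}

In this section, $n=2$. We need the following results from low dimensional topology.
\begin{enumerate}
\item[(T1)] $\Diff^+(D^2)\simeq SO(2)$ \cite{Sm}. The groups $\Diff(D^3)$ and $\Diff(S^1\times D^2)$ are equivalent to the groups of orthogonal automorphisms of these disc bundles, over a point and over diffeomorphisms of the circle respectively \cite[Appendix]{Ha83}.
\item[(T2)] In a handlebody of genus at least two, the space of systems of disjoint, properly embedded discs with non-contractible boundaries has weakly contractible components. Indeed, it fibres over a space of curve systems in the boundary, whose components are contractible \cite{Gr}, and the fibres are weakly contractible \cite[Theorem 1]{Ha99}.
\item[(T3)] The \emph{disc complex} $\Delta(K)$ of such a handlebody is contractible \cite[Theorem 5.3]{McC}. Its vertices are the isotopy classes of these discs, and its simplices are the sets of classes with disjoint representatives.
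\end{enumerate}
Note that a neck is essential if and only if the boundary of its waist is non-contractible in $\pd K$.

\begin{lemma}\label{lem:Hres}
If $g_1\geq2$, then $|\cH_\bullet(\bg)|\to\cH(\bg)$ is an equivalence.
\end{lemma}
\begin{proof}
Enlarge $\cH_p(\bg)$ by allowing the boxes to be arbitrary orientation preserving embeddings of the unit box, taken up to rotation about its axis. We still require the preimage of the domain to have a profile satisfying \eqref{eq:profile}. By isotopy extension, the enlarged space fibres over the space of tuples of disjoint embedded boxes. The similarities form an equivalent subspace of this base. So the enlargement does not change the weak homotopy type.

Now map the enlarged space to the space of handlebodies with ordered systems of co-oriented discs, by taking waists. This is again a fibration. A point of its fibre consists of profiles, parametrizations of the discs up to rotation, and extensions of these to tubular neighbourhoods. The profiles form a convex set. The other two choices are weakly contractible by (T1) and the uniqueness of tubular neighbourhoods.

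By (T2), we conclude that $\cH_p(\bg)$ is equivalent to the covering space $\hat\cH_p$ of $\cH(\bg)$ whose fibre is the set of isotopy classes of ordered, co-oriented systems of $p+1$ discs in $K^1$. The equivalences commute with the face maps, so $|\cH_\bullet(\bg)|\to|\hat\cH_\bullet|$ is an equivalence \cite[Theorem 2.2]{ERW}. The isotopy class of a system is specified by the classes of its discs, their co-orientations, and the order in which parallel discs are stacked. Thus $|\hat\cH_\bullet|$ is a fibre bundle over $\cH(\bg)$ with fibre $|N_\bullet(\Delta(K^1))|$. This is contractible by (T3) and Lemma \ref{lem:comb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R3}]
We show that $\cX(\bg)\to\cH(\bg)$ is an equivalence for every $\bg$.

Suppose first that $g_i\leq1$ for all $i$. Then $\cH(\bg)$ is the space of embeddings of a disjoint union of balls and solid tori, divided by the product of their diffeomorphism groups. By (T1) and the uniqueness of tubular neighbourhoods, $j:\cL^+(\bg)\to\cH(\bg)$ is an equivalence. The assertion follows from Proposition \ref{prop:low}.

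Suppose now that $g_1=\max g_i\geq2$. By isotopy extension, forgetting the arcs is a Serre fibration from $\cY^{\cH}_p(\bg)$ to a space of disjoint unions of handlebodies for which \eqref{eq:complexity} is smaller. Its restriction to the two-convex domains is $\cY_p(\bg)$. So, by the inductive hypothesis, $\cY_p(\bg)\to\cY^{\cH}_p(\bg)$ is an equivalence. By Proposition \ref{prop:surgery}, so is $\cX_p(\bg)\to\cH_p(\bg)$, for every $p$. By \cite[Theorem 2.2]{ERW} and Lemma \ref{lem:Hres}, the composition
\[
|\cX_\bullet(\bg)|\to\cX(\bg)\to\cH(\bg)
\]
is therefore an equivalence. Proposition \ref{prop:necks} and Lemma \ref{lem:criterion} complete the induction.
\end{proof}

Corollary \ref{cor:R3} is the statement that $\cX^2_g\to\cH_g$ is injective on path components.

\section{Proof of Theorem \ref{thm:Out} and Corollary \ref{cor:Out}}\label{sec:Out}

In this section, $n\geq3$. Let $R_g$ be the wedge of $g$ circles, so that $R_0$ is a point. Denote by $\widetilde\cX(\bg)$ the space of tuples in $\cX(\bg)$ equipped with \emph{markings}, that is, homotopy equivalences $R_{g_i}\to K^i$. Markings carry the compact-open topology, so $\widetilde\cX(\bg)\to\cX(\bg)$ is a fibration. Define $\widetilde\cX_p(\bg)$ and $\widetilde\cY_p(\bg)$ likewise, marking the components of $L\cup\gamma$ in the latter case.

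For $g\geq2$, the group $\FF_g$ has trivial centre, so the space of markings has contractible components. These are permuted simply transitively by $\Out(\FF_g)$. Thus $\widetilde\cX(g)$ is the homotopy fibre of $\cX^n_g\to B\Out(\FF_g)$, and Theorem \ref{thm:Out} is a special case of the following.

\begin{prop}\label{prop:marked}
The space $\widetilde\cX(\bg)$ is $(n-3)$-connected for every $\bg$.
\end{prop}
\begin{proof}
If $g_i\leq1$ for all $i$, then, by Proposition \ref{prop:low}, $\widetilde\cX(\bg)$ is equivalent to the space of embeddings into $\R^{n+1}$ of a disjoint union of points and circles. This is $(n-3)$-connected by general position.

Suppose that $g:=g_1=\max g_i\geq2$. A \emph{free splitting} of $\FF_g$ is a minimal action on a simplicial tree, not a point, with trivial edge stabilizers. The \emph{free splitting complex} $\Delta$ has a $k$-simplex for each isomorphism class of free splittings with $k+1$ orbits of edges and no vertices of valence two. Faces are obtained by collapsing edges, and a simplex is determined by its vertices \cite[Section 1]{HaMo}. This is Hatcher's sphere complex, and it is contractible \cite[Theorem 2.1]{Ha95}.

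Given a point of $\widetilde\cY_p(\bg)$, take the universal cover of the first component of $L\cup\gamma$ and collapse each lift of a component of $L$ to a point. Since the arcs are essential, we obtain a free splitting $T$ with $p+1$ ordered, oriented orbits of edges. It may have vertices of valence two. Recording the one-edge splitting given by each orbit, its orientation, and the order of the orbits along each subdivided edge identifies the isomorphism classes of such $T$ with $N_p(\Delta)$. Let $\widetilde\cY(T)\subset\widetilde\cY_p(\bg)$ be the open and closed subset corresponding to $T$.

\begin{claim}\label{claim:YT}
The space $\widetilde\cY(T)$ is $(n-3)$-connected, and in particular non-empty.
\end{claim}
\begin{proof}
Realize $T$ by a marked graph $\Gamma$ of the following form. Start with a disjoint union $B$ of wedges of circles, one for each orbit of vertices. Attach $2(p+1)$ whiskers at the base points, and join their free ends in pairs by $p+1$ distinguished edges.

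Let $\cY'$ be the space of pairs $(L,\gamma)\in\cY_p(\bg)$, with all components but the first marked, together with a map $f:\Gamma\to L\cup\gamma$ of the following kind. It takes the $i$-th distinguished edge onto $\gamma_i$ with constant speed, preserving the orientation. It takes the rest of $\Gamma$ by a homotopy equivalence to the union of the components of $L$ which meet $\gamma$. Composing $f$ with the marking of $\Gamma$ gives a map $\cY'\to\widetilde\cY(T)$ of fibrations over $\cY_p(\bg)$.

This map is an equivalence. To see this, fix $(L,\gamma)$ and a homotopy class of markings with tree $T$. A map $f$ in this class has a unique $\FF_g$-equivariant lift to the universal covers, and the lift induces an equivariant isomorphism of trees. There is only one such isomorphism. Indeed, an equivariant automorphism of $T$ translates the axis of each hyperbolic element along itself. Since the edge stabilizers are trivial, the axes of two non-commuting hyperbolic elements have bounded or empty intersection. So the automorphism fixes a point, and hence, by minimality, all of $T$. The lift of $f$ is thus determined on the distinguished edges. What remains to be chosen is an equivariant map from a free $\FF_g$-complex, relative to a subcomplex, into prescribed contractible covers of the components of $L$. These maps form a contractible space. Each of them induces the identity on the vertex stabilizers, and so defines a point of $\cY'$.

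Now restrict $f$ to $B$. This gives a fibration $\cY'\to\widetilde\cX(\bg')$, where $\bg'$ lists the genera of the components of $L$. The base is $(n-3)$-connected by the inductive hypothesis. A point of the fibre is obtained in two steps.

First, one chooses the images of the whiskers. These are paths in $L$ from given points to distinct points of $\pd L$. The handlebodies are obtained from their boundaries by attaching cells of dimension at least $n$, and coincidence of end points has codimension $n$. So these choices form an $(n-2)$-connected space.

Second, one chooses the arcs. The complement of $L$ is homotopy equivalent to the complement of a graph, and is therefore $(n-2)$-connected. So the space of paths in it with given ends is $(n-3)$-connected. By general position, the same is true of the space of disjoint embedded arcs, since double points first occur in families of dimension $n-1$.

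Thus the fibre is $(n-3)$-connected, and hence so is $\cY'$.
\end{proof}

By Proposition \ref{prop:surgery} and Claim \ref{claim:YT}, the maps $\widetilde\cX_p(\bg)\to N_p(\Delta)$ are $(n-2)$-connected. They commute with the face maps, since forgetting a neck collapses the corresponding edges. So $|\widetilde\cX_\bullet(\bg)|\to|N_\bullet(\Delta)|$ is $(n-2)$-connected \cite[Lemma 2.4]{ERW}. By Lemma \ref{lem:comb}, $|\widetilde\cX_\bullet(\bg)|$ is $(n-3)$-connected. Finally, by Proposition \ref{prop:necks} and homotopy lifting, every map $S^k\to\widetilde\cX(\bg)$ factors through this space up to homotopy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Out}]
By Theorem \ref{thm:Out}, $H_k(\cX^n_g)\cong H_k(\Out(\FF_g))$ for $k\leq n-3$. For $g\geq2k+4$, this group is the stable homology of $\Aut(\FF_g)$ \cite{HaVo}. By \cite{Ga}, that is $H_k(\Omega^\infty_0S^\infty)$.
\end{proof}

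\section{Appendix: The string lemma}\label{sec:string}

\begin{proof}[Proof of Lemma \ref{lem:string}]
Write $\Phi=\Phi_{\eta,b}$. We have $\Phi\leq\rho+C\eta$ everywhere, and $\Phi>0$ outside a fixed compact set. On each compact subset of the complement of $L\cup\gamma$, we have $\Phi\geq\rho-C\eta$. This proves the first assertion.

Near $\gamma$, set $r:=\dist(\cdot,\hat\gamma)$, $e:=\cd r$, $R^2:=r^2+b^2$ and $\lambda:=r^2/R^2\in[0,1]$. Let $T$ be the unit tangent of $\hat\gamma$ at the nearest point. (Where $r=0$, take for $e$ any unit vector orthogonal to $T$.) Since $\frac12D^2r^2=I-(1+O(r))\,T\otimes T$, we find
\begin{align*}
\cd\Phi={}&\cd\rho+\frac{\eta r}{R^2}\,e\,,\\
D^2\Phi={}&D^2\rho+\frac\eta{R^2}\Big(I-(1+O(r))\,T\otimes T-2\lambda\,e\otimes e\Big)\,.
\end{align*}
Thus, for $r$ small and any two-plane $\Pi$,
\begin{equation}\label{eq:trace}
\tr_\Pi D^2\Phi\geq\tr_\Pi D^2\rho+\frac\eta{R^2}J\,,\quad\text{where}\quad J:=2-\tfrac32|T^\Pi|^2-2\lambda|e^\Pi|^2\,.
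\end{equation}
Suppose that $\cd\Phi\neq0$ and that $\Pi$ is orthogonal to $\nu:=\cd\Phi/|\cd\Phi|$. Let $\omega$ be the length of the component of $\nu$ orthogonal to $T$ and $e$. Then
\[
|T^\Pi|^2+|e^\Pi|^2\leq2-\inner T\nu^2-\inner e\nu^2=1+\omega^2\,,
\]
so that
\begin{equation}\label{eq:omega}
J\geq-2\omega^2\,.
\end{equation}
Note also that, by (ii), the component of $\cd\rho$ orthogonal to $T$ is $O(r)$.

By compactness, it suffices to verify the second assertion along any sequence of zeros for which $\eta\to0$, the parameters converge, and the points converge to some $x\in\pd L\cup\gamma$. There are three cases.

If $x\notin\gamma$, then $q>0$ near $x$. So $\Phi\to\rho$ in $C^2$ near $x$, and the assertion follows from (ii).

If $x$ is an end point of $\gamma$, then $|\cd\Phi|\geq|\inner{\cd\rho}T|\geq C^{-1}$ near $x$. Hence $\omega\leq Cr$, and \eqref{eq:trace} and \eqref{eq:omega} give
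\[
\tr_\Pi D^2\Phi\geq\tr_\Pi D^2\rho-C\eta\,.
\]
This is eventually positive, since $\rho$ is admissible at $x$.

Finally, let $x\in\gamma\setminus L$. Then $\rho\geq c>0$ near $x$, so $R=e^{-\rho/\eta}\leq e^{-c/\eta}$ at the zeros of $\Phi$. In particular, $\eta/R\to\infty$. If $r>0$, then
\[
\inner{\cd\Phi}e=r\left(\frac\eta{R^2}+O(1)\right)>0\,,
\]
while $\cd\Phi=\cd\rho$ if $r=0$. So $\cd\Phi\neq0$, except at critical points of $\rho$ on $\gamma$. If $\lambda\leq\frac18$, then $J\geq\frac14$. If $\lambda>\frac18$, then $\eta r/R^2\geq\eta/(3R)$ is large. In that case $\nu$ is close to $e$, so $|e^\Pi|$ is small and again $J\geq\frac14$. Since $\eta/R^2\to\infty$, the right hand side of \eqref{eq:trace} is eventually positive.
\end{proof}

\end{document}
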